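\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\sCM}{\underline{CM}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgr}{\underline{gr}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\Kb}{K^b}

\begin{document}
\title[Maximal modifications beyond dimension three]{Maximal Modifications and Derived Equivalence Beyond Dimension Three}
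\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iyama and Wemyss proved that the maximal modification algebras (MMAs) of a three-dimensional normal Gorenstein domain form one complete derived equivalence class. We determine what remains of this theorem in higher dimension. First we show that MMAs are closed under derived equivalence, and hence under mutation, in every dimension and with no condition on the singular locus. This answers a question of theirs. We then show that uniqueness fails already for isolated canonical singularities of dimension four, and that it fails at the level of Grothendieck groups. An explicit family of cyclic quotients of hypersurfaces has maximal modifying modules with arbitrarily many different numbers of indecomposable summands.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and History}
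Let $R$ be a Gorenstein normal domain whose maximal ideals all have height $d$. As in \cite{IW}, we call $R$ a \emph{normal $d$-sCY ring}. A reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is maximal Cohen--Macaulay (=CM). A modifying module $M$ is \emph{maximal modifying} (=MM) if every reflexive $N$ with $M\oplus N$ modifying lies in $\add M$, and then $\End_R(M)$ is a \emph{maximal modification algebra} (=MMA). These algebras generalize the noncommutative crepant resolutions (=NCCRs) of Van den Bergh \cite{VdB}. When $R$ has canonical singularities, they are meant to play the role of minimal models.

The central result about MMAs is that for $d=3$ they form a complete derived equivalence class \cite[4.16]{IW}. This consists of two assertions.
\begin{itemize}
\item[(I)] \emph{Invariance.} A ring derived equivalent to an MMA of $R$ is an MMA of $R$.
\item[(U)] \emph{Uniqueness.} Any two MMAs of $R$ are derived equivalent.
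\end{itemize}
Iyama and Wemyss prove (I) when $\dim\Sing R\le1$ \cite[4.8]{IW}, and ask whether it always holds \cite[4.7]{IW}. The same restriction appears in their theorem that mutation preserves MM modules \cite[6.10(4)]{IW}.

Assertion (U) is the version for MMAs of the noncommutative Bondal--Orlov conjecture \cite[4.6]{VdB}. In higher dimension there are positive results for NCCRs satisfying a depth condition \cite{IW2} and for certain toric NCCRs \cite{SVdB}. Recently Enomoto \cite{En} proved (U) for complete local rings having an MM module which stays maximal on a three-dimensional isolated singularity cut out by a regular sequence. In another direction, Hirano \cite{Hi} extended the three-dimensional theorem to Gorenstein MMAs of $\mathbb{Q}$-Gorenstein rings.

In this paper we settle both (I) and (U) in every dimension, for arbitrary $R$ and also within the class of canonical singularities.

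\subsection{Derived Invariance of Maximality}
Our first result removes the hypothesis on the singular locus.

\begin{thm}[=\ref{closed}]\label{introA}
Let $R$ be a normal $d$-sCY ring. Then\\
\textnormal{(1)} The MMAs of $R$ are closed under derived equivalence.\\
\textnormal{(2)} Every left or right mutation of an MM module is MM.
\end{thm}

The proof in \cite{IW} detects the CM property from individual Ext groups, and this is where the singular locus enters. We keep instead the whole complex which computes the positive Ext groups, as is done for Auslander--Reiten duality in \cite{HI}. We show that this complex, and so its local cohomology, is a derived invariant (\ref{invariance}).

\subsection{Canonical Singularities of Dimension Four}
For a prime $p>120$, let $G$ be the cyclic group $\frac1p(1,-2,11,-22,12)$ and put
\begin{equation}\label{Rp}
R_p:=\left(\frac{\C[[x_1,\ldots,x_5]]}{(x_1^2x_2+x_2^p+x_3^2x_4+x_4^p+x_5^p)}\right)^{G}.
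\end{equation}
Write $|M|$ for the number of non-isomorphic indecomposable summands of $M$. This is the rank of $K_0(\proj\End(M))$, so it is a derived invariant of $\End(M)$.

\begin{thm}[=\ref{main}]\label{introB}
The ring $R_p$ is a four-dimensional Gorenstein isolated canonical singularity. If $p>132r-12$, then it has MM modules $M_0,\ldots,M_r$, all of them CM generators, with
\[
|M_k|=p-2k.
\]
In particular the MMAs $\End_{R_p}(M_k)$ are pairwise not derived equivalent.
\end{thm}

For instance, $R_{127}$ has an MMA with $127$ simple modules and another with $125$. It also follows that the $3$-Calabi--Yau category $\sCM R_p$ has maximal $2$-rigid objects of different sizes. This does not happen for maximal rigid objects in $2$-Calabi--Yau categories \cite{ZZ}.

\begin{cor}[=\ref{range}]\label{introC}
The theorem that MMAs form a complete derived equivalence class holds for all normal $d$-sCY rings if and only if $d\le3$. For each $d\ge4$ it fails for complete local canonical singularities over $\C$, and the number of derived equivalence classes is not bounded in terms of $d$.
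\end{cor}

We do not decide (U) for terminal singularities of dimension four, nor whether two NCCRs in dimension four are always derived equivalent.

The proof of \ref{introB} has three steps. In \S4 we construct a small maximal rigid object for a gentle algebra $A$ whose surface is a torus with one hole. In \S5 we locate $A$ in the McKay quiver of $G$, and use Koszul duality to obtain MM modules on $\C^5/G$. Finally we restrict these to a hyperplane section. The weights of $G$ are chosen so that this section can be canonical.

The obstruction on the torus has a history. The algebra $A$ is a subdivided form of Bondal's quiver with relations, which was used by Kuznetsov \cite{Ku} against the Jordan--H\"older property, and the same torus obstructs the existence of silting objects \cite{CJS}. Our chord combinatorics is that of higher cluster categories of type $A$ \cite{BM,HJ}. The description of a singularity category as a double quotient follows \cite{KY}. The lifting argument for hyperplane sections is close to that of \v{C}esnavi\v{c}ius \cite{Ce}.

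\subsection{Conventions}
Modules are finitely generated left modules, and $\Hom_R(M,N)$ is regarded as an $\End_R(M)$-module. For a module finite $R$-algebra $\Lambda$, the category $\CM\Lambda$ consists of the $\Lambda$-modules which are CM over $R$. Stable categories are underlined. We write $\gr$ for the category of $\Z$-graded modules, with $Y(j)_n=Y_{j+n}$. The cohomological truncation of a complex to degrees greater than $n$ is $t_{>n}$, and $\tau$ is the Auslander--Reiten translation.

\section{Preliminaries}

\subsection{Modifying Modules and Local Cohomology}
Let $R$ be normal $d$-sCY, let $M\neq0$ be modifying, and put $\Lambda:=\End_R(M)$. Then $\Lambda$ is a symmetric $R$-order \cite[2.10]{IW}. Hence $\Ext^{>0}_\Lambda(X,\Lambda)=0$ for all $X\in\CM\Lambda$, and by \cite[4.4.1]{Bu}
\begin{equation}\label{buch}
\sCM\Lambda\simeq\Db(\fmod\Lambda)/\Kb(\proj\Lambda).
\end{equation}
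We call $Y\in\CM\Lambda$ \emph{modifying} if $\End_\Lambda(Y)\in\CM R$.

\begin{lemma}\label{translate}
The functor $\Hom_R(M,-)$ is an equivalence from the reflexive modules $N$ with $M\oplus N$ modifying to the modifying modules in $\CM\Lambda$. Thus $M$ is MM if and only if every modifying module in $\CM\Lambda$ is projective.
\end{lemma}
\begin{proof}
The functor is an equivalence on reflexive modules which takes $\add M$ to $\proj\Lambda$ \cite[2.5(4)]{IW}. The modules $\Hom_R(M,N)$ and $\Hom_R(N,M)$ are $R$-dual to each other \cite[2.9]{IW}, so one is CM if and only if the other is.
\end{proof}

For $X,Y\in\CM\Lambda$ define
\[
\E_\Lambda(X,Y):=t_{>0}\RHom_\Lambda(X,Y)\in\D(R).
\]

\begin{lemma}\label{localcoh}
Let $X,Y\in\CM\Lambda$.\\
\textnormal{(1)} $H^i_\m(\Hom_\Lambda(X,Y))\cong H^{i-1}_\m(\E_\Lambda(X,Y))$ for all maximal ideals $\m$ and all $i<d$.\\
\textnormal{(2)} If $R$ is a local isolated singularity, then $\Hom_\Lambda(X,Y)\in\CM R$ if and only if $\Ext^i_\Lambda(X,Y)=0$ for $1\le i\le d-2$.
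\end{lemma}
\begin{proof}
(1) A projective resolution of $X$ represents $\RHom_\Lambda(X,Y)$ by a complex of CM $R$-modules in non-negative degrees. Its local cohomology therefore vanishes in degrees less than $d$. Now use the triangle $\Hom_\Lambda(X,Y)\to\RHom_\Lambda(X,Y)\to\E_\Lambda(X,Y)\to$.

(2) At a non-maximal prime, $\Lambda$ is a projective module over a regular local ring. So $M$ is free there \cite[4.4]{AuG}, $\Lambda$ is a matrix algebra, and $X$ is projective. Thus $\E_\Lambda(X,Y)$ has finite length cohomology and equals its own local cohomology. Apply (1).
\end{proof}

\subsection{Hyperplane Sections}
We use the following lifting theorem \cite[1.6, 1.7]{ADS}. Let $\Lambda$ be a module finite algebra over a complete local ring $(S,\m)$, and let $f\in\m$ be $\Lambda$-regular. If $Y$ is a $\Lambda/f\Lambda$-module with $\Ext^2_{\Lambda/f\Lambda}(Y,Y)=0$, then $Y\cong\widetilde Y/f\widetilde Y$ for some $\Lambda$-module $\widetilde Y$ on which $f$ is regular.

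\begin{prop}\label{section}
Let $(S,\m)$ be a complete local Gorenstein normal domain and $0\ne f\in\m$. Suppose that $R:=S/(f)$ is an isolated singularity of dimension at least four. If $M\in\CM S$ is MM, then $\overline M:=M/fM$ is an MM $R$-module, and $|\overline M|=|M|$.
\end{prop}
\begin{proof}
Put $\Lambda:=\End_S(M)$ and $\overline\Lambda:=\Lambda/f\Lambda$. The ring $S$ is regular at the non-maximal primes containing $f$, so $M$ is free there. Hence $\overline\Lambda\to\End_R(\overline M)$ is an isomorphism on the punctured spectrum. Both sides are reflexive, so it is an isomorphism. Thus $\overline M$ is modifying. Also $|\overline M|=|M|$, since $\Lambda$ and $\overline\Lambda$ have the same simple modules.

Let $Y\in\CM\overline\Lambda$ be modifying. Since $\dim R\ge4$, we have $\Ext^i_{\overline\Lambda}(Y,Y)=0$ for $i=1,2$ by \ref{localcoh}(2). So $Y$ lifts to some $\widetilde Y$, necessarily in $\CM\Lambda$. Applying $\Hom_\Lambda(\widetilde Y,-)$ to $0\to\widetilde Y\xrightarrow{f}\widetilde Y\to Y\to0$ gives an exact sequence
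\[
0\to\End_\Lambda(\widetilde Y)\xrightarrow{f}\End_\Lambda(\widetilde Y)\to\End_{\overline\Lambda}(Y)\to\Ext^1_\Lambda(\widetilde Y,\widetilde Y)\xrightarrow{f}\Ext^1_\Lambda(\widetilde Y,\widetilde Y)\to0.
\]
By Nakayama's lemma $\Ext^1_\Lambda(\widetilde Y,\widetilde Y)=0$, and then $\End_\Lambda(\widetilde Y)\in\CM S$. Since $M$ is MM, $\widetilde Y$ is projective, and hence so is $Y$. We conclude by \ref{translate}.
\end{proof}

The opposite direction is due to Enomoto \cite[1.2]{En}. We include the case that we need.

\begin{lemma}\label{ascent}
Let $R$ be a complete local normal $d$-sCY ring with $d\ge2$. If $M$ is an MM $R$-module, then $M[[t]]$ is an MM $R[[t]]$-module, and $|M[[t]]|=|M|$.
\end{lemma}
\begin{proof}
The endomorphism ring of $M[[t]]$ is $\Lambda[[t]]$, where $\Lambda=\End_R(M)$. It is CM and has the same simple modules as $\Lambda$. Let $Y\in\CM\Lambda[[t]]$ be modifying. At the primes of $R[[t]]$ corresponding to height one primes of $R=R[[t]]/(t)$, the algebra $\Lambda[[t]]$ is a matrix algebra over a regular ring, so $Y$ is projective there. Hence the map of reflexive $R$-modules $\End(Y)/t\End(Y)\to\End_\Lambda(Y/tY)$ is an isomorphism. Thus $Y/tY$ is modifying, so projective, and therefore $Y$ is projective.
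\end{proof}

\subsection{Gradings}
The next lemma is a version of \cite[6.1]{KMV}.

\begin{lemma}\label{gradable}
Let $S=\C\oplus S_1\oplus\cdots$ be a finitely generated commutative graded algebra, let $\Gamma$ be a module finite graded $S$-algebra, and let $\widehat\Gamma$ be its completion at $\m=S_{>0}$. A $\widehat\Gamma$-module $Y$ with $\Ext^1_{\widehat\Gamma}(Y,Y)=0$ is the completion of a graded $\Gamma$-module.
\end{lemma}
\begin{proof}
Let $\partial$ be the Euler derivation of $\widehat\Gamma$. The action $\lambda(y,y')=(\lambda y,\lambda y'+\partial(\lambda)y)$ makes $Y\oplus Y$ a self-extension of $Y$. A splitting gives a linear map $\nabla\colon Y\to Y$ with $\nabla(\lambda y)=\partial(\lambda)y+\lambda\nabla(y)$.

This map preserves each $\m^nY$. Its eigenvalues on $\m^nY/\m^{n+1}Y$ are obtained from those on $Y/\m Y$ by adding integers $\ge n$. So for each $c\in\C$ the generalized $c$-eigenspaces of the $Y/\m^nY$ stabilize to a finite dimensional subspace $Y_c\subseteq Y$, and $Y=\prod_cY_c$. We have $\Gamma_jY_c\subseteq Y_{c+j}$. Give $Y_c$ the degree $\lfloor\operatorname{Re}c\rfloor$. Then $\bigoplus_cY_c$ is a graded $\Gamma$-module, generated by lifts of a basis of $Y/\m Y$, with completion $Y$.
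\end{proof}

\section{Derived Equivalences in Dimension $d$}

In this section $R$ is any normal $d$-sCY ring, and $\Lambda=\End_R(M)$ with $M\ne0$ modifying.

\begin{lemma}\label{shifting}
Let $X,Y\in\CM\Lambda$. In $\D(R)$ the following hold.\\
\textnormal{(1)} $\E_\Lambda(X,Y)$ depends only on the isomorphism classes of $X$ and $Y$ in $\sCM\Lambda$.\\
\textnormal{(2)} $\E_\Lambda(X,Y)[-n]\cong t_{>n}\RHom_\Lambda(X,\Omega^nY)$ for all $n\ge0$.\\
\textnormal{(3)} $\E_\Lambda(\Omega X,\Omega Y)\cong\E_\Lambda(X,Y)$.
\end{lemma}
\begin{proof}
The complex $\E_\Lambda$ vanishes if either argument is projective. This gives (1). It also shows that the connecting maps
\[
\RHom_\Lambda(X,Y)\longrightarrow\RHom_\Lambda(X,\Omega Y)[1]\longleftarrow\RHom_\Lambda(\Omega X,\Omega Y)
\]
are isomorphisms on cohomology in positive degrees. This gives (3), and (2) follows by induction on $n$.
\end{proof}

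Let $T\in\Kb(\proj\Lambda)$ be a tilting complex, and let $\Gamma$ be its endomorphism $R$-algebra. By \cite[4.6(1)]{IW} and its proof, $\Gamma\cong\End_R(N)$ as $R$-algebras for some modifying $N$. The derived equivalence $\Phi=\RHom_\Lambda(T,-)$ preserves $\Db(\fmod-)$ and $\Kb(\proj-)$ \cite{Ri}. By \eqref{buch} it induces an equivalence $\sCM\Lambda\to\sCM\Gamma$, which we write $X\mapsto X'$.

\begin{thm}\label{invariance}
For all $X,Y\in\CM\Lambda$ we have $\E_\Lambda(X,Y)\cong\E_\Gamma(X',Y')$ in $\D(R)$. Consequently
\[
H^i_\m(\Hom_\Lambda(X,Y))\cong H^i_\m(\Hom_\Gamma(X',Y'))
\]
for all maximal ideals $\m$ and all $i<d$. In particular $X$ is modifying if and only if $X'$ is.
\end{thm}
\begin{proof}
Let $B$ be the dg endomorphism $R$-algebra of $T$. The equivalence $\Phi$ is built from $\Hom^\bullet_\Lambda(T,-)$ and the restriction functors along the quasi-isomorphisms $B\leftarrow t_{\le0}B\to\Gamma$ \cite{Ke}. These are $R$-linear dg functors, so $\Phi$ preserves $\RHom$ complexes as objects of $\D(R)$.

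Choose $w$ such that $T$ lies in degrees $[-w,w]$, and put $c:=w+d+1$. For any $Z\in\CM\Lambda$, the complex $\Phi Z$ has cohomology in degrees $[-w,w]$. Brutal truncation of a projective resolution gives a triangle
\[
Q_Z\to\Phi Z\to Z^\flat[c]\to
\]
in which $Q_Z$ is a complex of projectives in degrees $(-c,w]$. The module $Z^\flat$ is a $d$-th syzygy, hence CM, and $Z^\flat\cong\Omega^cZ'$ in $\sCM\Gamma$.

Both $\RHom_\Gamma(Q_X,\Phi Z)$ and $\RHom_\Gamma(X^\flat[c],Q_Z)$ have cohomology only in degrees at most $c+w$. For the second complex this uses $\Ext^{>0}_\Gamma(X^\flat,\Gamma)=0$. So for $n:=c+w+1$ we have
\[
t_{>n}\RHom_\Lambda(X,Z)\cong t_{>n}\RHom_\Gamma(X^\flat[c],\Phi Z)\cong t_{>n}\RHom_\Gamma(X^\flat,Z^\flat).
\]
The number $n$ is independent of $Z$, so we may take $Z=\Omega^nY$. By \ref{shifting},
\begin{align*}
\E_\Lambda(X,Y)[-n]&\cong t_{>n}\RHom_\Lambda(X,\Omega^nY)\\
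&\cong t_{>n}\RHom_\Gamma(\Omega^cX',\Omega^{c+n}Y')\cong\E_\Gamma(X',Y')[-n].
\end{align*}
The other assertions follow from \ref{localcoh}(1).
\end{proof}

\begin{cor}\label{closed}
Let $R$ be a normal $d$-sCY ring with an MM module $M$.\\
\textnormal{(1)} Every ring derived equivalent to $\End_R(M)$ is isomorphic to an MMA of $R$. If $L$ is reflexive and $\End_R(L)$ is such a ring, then $L$ is MM.\\
\textnormal{(2)} Every left or right mutation of $M$ is MM.
\end{cor}
\begin{proof}
(1) By \cite{Ri} the ring has the form $\Gamma$ above. By \ref{translate}, $\sCM\Lambda$ has no non-zero modifying object. By \ref{invariance} neither has $\sCM\Gamma$, so $\Gamma$ is an MMA. For the second statement, note that $R$ is the centre of $\End_R(L)$. So being modifying, and the criterion in \ref{translate}, depend only on the ring $\End_R(L)$.

(2) Mutation gives a derived equivalence \cite[6.8]{IW}, so (1) applies.
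\end{proof}

\section{Rigid Objects on a Torus}

\subsection{The Algebra and its Surface}
Consider the eleven lattice points
\[
I:=\{(0,0)\}\cup\pm\{(1,0),(0,1),(2,1),(1,2),(2,2)\}\subset\Z^2.
\]
Let $A$ be the $\C$-algebra with basis the pairs $(v,w)\in I^2$ such that $w-v\in\{0,1\}^2$. The product $(u,v)(v,w)$ is $(u,w)$ when this is a basis element, and all other products are zero. The quiver of $A$ consists of the path
\[
(-2,-2)\xrightarrow{a_1}(-2,-1)\xrightarrow{a_2}(-1,0)\xrightarrow{a_3}(0,0)\xrightarrow{a_4}(0,1)\xrightarrow{a_5}(1,2)\xrightarrow{a_6}(2,2)
\]
and the path $b_1\cdots b_6$ obtained by swapping coordinates. All paths of length two vanish except $a_3a_4$ and $b_3b_4$. So $A$ is gentle and has finite global dimension, and $A\cong A^{\rm op}$.

On $\Db(\fmod A)$ put $F:=\tau[-3]$ and
\[
\mathcal H^i(Y,Y'):=\bigoplus_{j\in\Z}\Hom(Y,F^jY'[i]).
\]
We call $Y$ \emph{rigid} if $\mathcal H^i(Y,Y)=0$ for $i=1,2,3$. A rigid object $X$ is \emph{maximal rigid} if every indecomposable $Y$ with $X\oplus Y$ rigid lies in the $F$-orbit of a summand of $X$.

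We use the surface model of $\Db(\fmod A)$ from \cite{OPS}, with gradings expressed through a line field as in \cite{HKK,LP,APS}. The surface $\Sigma$ is a thickened ribbon graph. Its vertices are the ten maximal non-zero paths of $A$, and each gives a marked point on $\partial\Sigma$. Its edges are the elements of $I$, ordered at each vertex as they occur along the path.

In our case the graph has two trivalent vertices $a_3a_4$ and $b_3b_4$, joined by three chains, which consist of the negative points of $I$, the origin, and the positive points. The chains have the same cyclic order at both vertices, so $\Sigma$ is a torus with one hole. The two hexagons of the quiver give simple closed curves which form a basis of $H_1(\Sigma)$. Each has three direct and three inverse homotopy letters, and so has winding number zero. Therefore the line field is homotopic to a constant one.

We may thus take $\Sigma$ to be $\mathbb R^2/\Z^2$ minus an arbitrarily small round disc. Angles are measured in units of $\pi$, and the \emph{positive} direction on $\partial\Sigma$ is that of increasing polar angle. Arcs join marked points and are drawn perpendicular to the boundary. A \emph{grading} of an arc is a continuous real function $\phi$ lifting the direction of its tangent line, which lies in $\mathbb R/\Z$. The model then reads as follows.

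\begin{thm}[{\cite[\S\S2, 3, 5]{OPS}, see also \cite{HKK}}]\label{model}
\textnormal{(1)} The indecomposables of $\Db(\fmod A)$ are the non-trivial homotopy classes of graded arcs, together with band objects. A band object $Y$ has $\Hom(Y,Y[1])\ne0$.\\
\textnormal{(2)} The shift $[1]$ adds $1$ to the grading. The functor $\tau$ slides both ends of an arc to the next marked point in the positive direction, without changing the grading away from the boundary.\\
\textnormal{(3)} Let $Y,Y'$ be graded arcs. Push the ends of $Y'$ slightly in the negative direction, and put the arcs in minimal position. Then the crossings give a basis of $\bigoplus_n\Hom(Y,Y'[n])$. A crossing at which the gradings are $\phi$ and $\phi'$ has degree $n=\lceil\phi-\phi'\rceil$.
\end{thm}

A \emph{graded end} is a marked point together with a lift to $\mathbb R$ of the radial direction there. Both $\tau$ and $[1]$ act on graded ends, and a full turn gives $\tau^{10}x=x[2]$. (This agrees with the invariant of \cite{AG}, as $A$ has $10$ maximal paths and $12$ arrows.) Fix a graded end $x_0$. Every graded end has the form $\tau^ax_0[n]$, where $(a,n)$ is unique modulo $(10,-2)$. We define its \emph{residue} to be
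\[
3a+n\in\Z/28\Z.
\]
Two graded ends have the same residue if and only if they lie in the same $F$-orbit.

\subsection{Peripheral Arcs}
An arc is \emph{peripheral} if it is homotopic into $\partial\Sigma$. For $a<b$, let $Y(a,b,n)$ be the peripheral arc which starts with the graded end $\tau^ax_0[n]$ and runs along $b-a$ boundary segments in the positive direction. Its tangent turns by $\frac12$ after leaving the boundary and by $\frac12$ again before returning, so its other end is $\tau^bx_0[n+1]$. We associate to it the \emph{chord}
\[
(u,v):=(3a+n,\ 3b+n+1).
\]
This identifies $F$-orbits of peripheral graded arcs with pairs of integers such that $v-u\in\{4,7,10,\ldots\}$, modulo translation by $28$. Two chords \emph{cross} if $u<u'<v<v'$ or $u'<u<v'<v$.

\begin{lemma}\label{chords}
Let $Y=Y(a,b,n)$ have chord $(u,v)$, and let $Y'$ be a graded arc. Then $\mathcal H^i(Y,Y')\neq0$ for some $i\in\{1,2,3\}$ if and only if one of the following holds.\\
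\textnormal{(1)} $Y'$ is not peripheral, and the residue of one of its ends is represented by an integer $\rho$ with $u<\rho<v$.\\
\textnormal{(2)} $Y'$ is peripheral, and some translate of its chord by a multiple of $28$ crosses $(u,v)$.
\end{lemma}
\begin{proof}
In the universal cover, a lift of $Y$ cuts off a half-disc. A pushed lift of $Y'$ crosses it if and only if exactly one of its ends was at a marked point $c$ with $a<c\le b$. Write this end as $\tau^cx_0[n']$, and let $\theta$ be the grading of $\tau^cx_0$. We may draw the crossing where $Y$ is parallel to the boundary and $Y'$ is radial. The gradings there are $\theta+n+\frac12$ and $\theta+n'$, so the degree is zero exactly when $n'=n+1$.

Suppose that $Y'$ is not peripheral. Then $\mathcal H^i(Y,Y')\ne0$ if and only if it has an end of residue $\rho$ with $\rho+i\in\{u+4,u+7,\ldots,v\}$. Letting $i=1,2,3$ gives (1).

Suppose that $Y'$ is peripheral. Then $\Hom(Y,Y')\ne0$ if and only if $Y'=Y(a',b',n)$ with $a'\le a<b'\le b$, or $Y'=Y(a',b',n+1)$ with $a<a'\le b<b'$. Hence $\mathcal H^i(Y,Y')\ne0$ if and only if some translate $(u',v')$ of its chord satisfies one of
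\begin{align*}
u'+i&\equiv u\pmod3,& u'+i&\le u,& u+4\le v'+i&\le v;\\
u'+i&\equiv v\pmod3,& v'+i&\ge v+4,& u+4\le u'+i&\le v.
\end{align*}
In each line the congruence determines $i\in\{1,2,3\}$. Since $v-u\equiv v'-u'\equiv1\pmod 3$, the inequalities then say $u'<u<v'<v$ and $u<u'<v<v'$ respectively.
\end{proof}

\subsection{A Small Maximal Rigid Object}
The next lemma uses both that the genus is one and that the line field is constant.

\begin{lemma}\label{residues}
If a non-peripheral graded arc $Y$ is rigid, then its two ends have different residues.
\end{lemma}
\begin{proof}
Allow the ends of $Y$ to slide along the boundary, and suppose first that $Y$ cannot be made embedded in this way. Then its geodesic representative on the punctured hyperbolic torus crosses itself. So two lifts of $Y$ have interlacing ends on four different boundary lines of the universal cover. Their crossing, and its degree $n$, are unaffected by sliding the ends of either lift. By \ref{model}, $\Hom(Y,\tau^jY[n])\neq0$ for all $j\in\Z$. Thus $\mathcal H^{n+3j}(Y,Y)\ne0$ for all $j$, which contradicts rigidity.

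An embedded non-peripheral arc on a torus with one hole is isotopic to a straight segment of rational slope. Such a segment has constant grading $\phi$ and meets the hole at opposite points. Hence $Y$ is obtained from it by winding the second end around the hole through some angle $s\in\mathbb R$, and then, nearer the boundary, winding both ends together.

Suppose that $|s|>1$. After winding through the angle $\pm1$, the second end crosses the first. The corresponding two lifts cross exactly once and have distinct endpoints, so this crossing cannot be removed. At the crossing the first end has grading $\phi$. The second has grading $\phi\pm(1-\delta)$, where $0<\delta<\frac12$ is the angle between the spiral and the radius. By \ref{model}(3), the two orderings of the branches give morphisms of degrees $0$ and $1$. Thus $\Hom(Y,Y[1])\ne0$, again a contradiction.

So $|s|\le1$. The second endpoint is reached from the first by turning through $1+s\in[0,2]$, and its grading exceeds that of the first by $s$. Therefore the graded ends are $x$ and $\tau^jx[-1]$ for some $0\le j\le10$. Their residues differ by $3j-1$, which lies in $[-1,29]$ and is neither $0$ nor $28$.
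\end{proof}

\begin{prop}\label{small}
The object $X:=\bigoplus_{b=1}^9Y(0,b,0)$ is maximal rigid, and its nine summands lie in different $F$-orbits.
\end{prop}
\begin{proof}
The chords of $X$ are $(0,4),(0,7),\ldots,(0,28)$. They are distinct, and no two of their translates cross. So $X$ is rigid by \ref{chords}.

Let $Y$ be indecomposable with $X\oplus Y$ rigid. By \ref{model}(1), $Y$ is a graded arc. If it were not peripheral, then \ref{chords} applied to the chord $(0,28)$ would force both its ends to have residue $0$, contrary to \ref{residues}. So $Y$ is peripheral, with chord $(u,v)$ say.

This chord does not cross its own translates, so $v-u\le28$. It does not cross any translate of $(0,28)$, so we may assume $0\le u<v\le28$. If $u>0$, then one of $u+1,u+2,u+3$ has the form $3b+1$ with $1\le b\le 9$, and $(u,v)$ crosses $(0,3b+1)$. Hence $u=0$, and $Y$ lies in the $F$-orbit of a summand of $X$.
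\end{proof}

\section{Maximal Modifications in Dimension Four}

Fix $r\ge1$ and a prime $p>132r-12$. Give $x_1,\ldots,x_5$ the weights
\[
(1,0),\quad(-2,0),\quad(0,1),\quad(0,-2),\quad(1,1)\ \in\Z^2.
\]
Under $\pi\colon\Z^2\to\Z/p\Z$, $(i,j)\mapsto i+11j$, these become the weights of $G=\frac1p(1,-2,11,-22,12)$. They are non-zero and sum to zero, so $S:=\C[x_1,\ldots,x_5]^G$ is a Gorenstein isolated singularity.

Put $\Lambda:=\C[x_1,\ldots,x_5]\#G$, graded by $\deg x_i=1$. It is isomorphic to the endomorphism algebra of the $S$-module $\C[x_1,\ldots,x_5]$, and it is an NCCR \cite[5.6, 5.7]{IW}. Its Koszul dual is $\Lambda^!=\bigwedge(\xi_1,\ldots,\xi_5)\#G$, where $\xi_i$ has degree $1$ and the weight opposite to that of $x_i$. Both algebras have primitive idempotents $e_\chi$ indexed by $\chi\in\Z/p\Z$.

\subsection{The Gentle Algebra Inside the McKay Quiver}
Define
\[
J:=\bigcup_{k=0}^{r-1}\bigl(I+(0,6k)\bigr),\qquad\Delta:=\{1+\pi(2v):v\in J\},\qquad e:=\sum_{\chi\in\Delta}e_\chi.
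\]
The bound on $p$ gives
\begin{equation}\label{box}
|i|\le10,\quad|j|\le12r-2,\quad\pi(i,j)=0\quad\Longrightarrow\quad(i,j)=(0,0).
\end{equation}
In particular $\Delta$ has $11r$ elements and does not contain $0$.

\begin{lemma}\label{corner}
\textnormal{(1)} The algebra $e\Lambda^!e$ is a product of $r$ copies of the trivial extension $A\oplus DA$, where $D=\Hom_\C(-,\C)$.\\
\textnormal{(2)} Put $\ell(v_1,v_2):=v_1+v_2$. A basis element from $v$ to $w$ has degree $\ell(w)-\ell(v)$ if it lies in $A$, and degree $\ell(w)-\ell(v)+5$ if it lies in $DA$.\\
\textnormal{(3)} The algebra $\Lambda/\Lambda(1-e)\Lambda$ is finite dimensional.
\end{lemma}
\begin{proof}
For $v,w\in J$, the component of $e\Lambda^!e$ from $v$ to $w$ has as basis the exterior monomials whose weight $\mu\in\Z^2$ satisfies $\pi(2w-2v-\mu)=0$. Since $\mu\in[-2,2]^2$, this means $\mu=2(w-v)$ by \eqref{box}.

A monomial has weight in $2\Z^2$ if and only if it contains all or none of $\xi_1,\xi_3,\xi_5$. So the monomials which occur are the products of $\xi_2$, $\xi_4$ and $\eta:=\xi_1\xi_3\xi_5$. These three elements give the steps $w-v=(1,0)$, $(0,1)$ and $(-1,-1)$, and have degrees $1$, $1$ and $3$. In particular no monomial joins different translates of $I$.

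On each translate, the monomials not involving $\eta$ span a copy of $A$. Signs do not matter here, since $A$ has monomial relations. The remaining monomials span an ideal of square zero. Taking the coefficient of $\xi_1\cdots\xi_5$ is a symmetric non-degenerate trace, because $5$ is odd. It identifies this ideal with the bimodule $DA$. This proves (1) and (2).

The arrows of the McKay quiver between vertices of $\Delta$ are dual to the degree one elements $\xi_2$ and $\xi_4$. They all change $\ell$ in the same direction, so they form no oriented cycle. This proves (3).
\end{proof}

Put $\Gamma:=(1-e)\Lambda(1-e)$. Then $\Gamma\cong\End_S(L)$, where $L$ is a sum of $p-11r$ isotypic components of $\C[x_1,\ldots,x_5]$. The module $L$ is modifying, and it is a generator since $0\notin\Delta$. Write $\sCM^\Z\Gamma$ for the stable category of graded CM $\Gamma$-modules.

\begin{prop}\label{dictionary}
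There are $r$ full subcategories $\mathcal D_1,\ldots,\mathcal D_r$ of $\sCM^\Z\Gamma$, each triangle equivalent to $\Db(\fmod A)$, with the following properties.\\
\textnormal{(1)} Every indecomposable object has a degree shift in some $\mathcal D_k$. For $Y\in\mathcal D_k$ indecomposable, the degree shifts of $Y$ which lie in $\mathcal D_k$ are the objects $F^jY$.\\
\textnormal{(2)} For $Y\in\mathcal D_k$, $Y'\in\mathcal D_{k'}$ and $i>0$, the ungraded group $\Ext^i_\Gamma(Y,Y')$ is $\mathcal H^i(Y,Y')$ if $k=k'$, and is zero otherwise.\\
\textnormal{(3)} Each $\mathcal D_k$ contains degree shifts of exactly eleven of the modules $(1-e)\Lambda e_\chi$ with $\chi\in\Delta$.
\end{prop}
\begin{proof}
Let $\mathcal N\subset\Db(\gr\Lambda)$ be the thick subcategory generated by all degree shifts of the simples at $\chi\in\Delta$ and of the projectives at $\chi\notin\Delta$. We compute $\Db(\gr\Lambda)/\mathcal N$ in two ways. Both use that a Serre quotient induces a Verdier quotient of bounded derived categories \cite[3.2]{Mi}.

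First, multiplication by $1-e$ is a Serre quotient $\gr\Lambda\to\gr\Gamma$. By \ref{corner}(3), its kernel is generated by the simples at $\Delta$. It sends the projectives outside $\Delta$ to the projective $\Gamma$-modules. By the graded form of \eqref{buch}, $\Db(\gr\Lambda)/\mathcal N\simeq\sCM^\Z\Gamma$.

Second, Koszul duality \cite[2.12.5, 2.12.6]{BGS} is an equivalence $\Db(\gr\Lambda)\simeq\Db(\gr\Lambda^!)$. It sends the projective at $\chi$ to the simple at $\chi$, and the simple at $\chi$ to the injective at $\chi$. It transforms $(1)$ into $(-1)[1]$. Multiplication by $e$ is the Serre quotient of $\gr\Lambda^!$ by the simples outside $\Delta$, and it sends the injectives at $\Delta$ to the injective $e\Lambda^!e$-modules. As $e\Lambda^!e$ is self-injective, we obtain
\[
\sCM^\Z\Gamma\simeq\sgr(e\Lambda^!e),\qquad(1)\longleftrightarrow(-1)[1].
\]
Under this equivalence $(1-e)\Lambda e_\chi$ corresponds to the simple module at $\chi$, for $\chi\in\Delta$.

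Now consider one of the $r$ factors in \ref{corner}(1), and regrade its modules by subtracting $\ell(v)$ at the vertex $v$. By \ref{corner}(2), this places $A$ in degree $0$ and $DA$ in degree $5$. So its graded module category is a product of five blocks, permuted cyclically by $(1)$. Each block is the module category of the repetitive algebra of $A$, with Nakayama functor $(5)$.

Let $\mathcal D_k$ be the stable category of one block of the $k$-th factor. By Happel's theorem \cite[II.4.9]{Ha}, $\mathcal D_k\simeq\Db(\fmod A)$. On objects we have $\tau=\Omega^2(5)$, so $(5)[-5]=\tau[-3]=F$. Finally
\[
\Ext^i_\Gamma(Y,Y')=\bigoplus_{j\in\Z}\Hom_{\sCM^\Z\Gamma}(Y,Y'(j)[i])\qquad(i>0).
\]
All three assertions follow.
\end{proof}

\subsection{The Maximal Modifying Modules}
A hat denotes completion at the origin.

\begin{prop}\label{fivefold}
For each $0\le k\le r$ there is an MM $\widehat S$-module $N_k$ which is a CM generator and has $|N_k|=p-2k$.
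\end{prop}
\begin{proof}
By \ref{localcoh}(2), a module $Y\in\CM\widehat\Gamma$ is modifying if and only if $\Ext^i_{\widehat\Gamma}(Y,Y)=0$ for $i=1,2,3$. In that case it is the completion of a graded CM module by \ref{gradable}. The positive Ext groups between graded CM $\Gamma$-modules have finite length, so completion does not change them. Moreover, completion preserves indecomposability, and identifies two indecomposables only if they differ by a degree shift. This is \cite[15.2]{Y}, applied to the corresponding graded CM $S$-modules.

It now follows from \ref{translate} and \ref{dictionary} that, up to additive closure, the modifying $\widehat S$-modules $N$ with $\widehat L\in\add N$ correspond to tuples $(Y_1,\ldots,Y_r)$ of rigid objects $Y_j\in\mathcal D_j$, whose summands are taken up to $F$. The module $N$ is MM if and only if every $Y_j$ is maximal rigid. Also $|N|$ is $p-11r$ plus the total number of $F$-orbits of indecomposable summands of the $Y_j$.

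The module $N_0:=\C[[x_1,\ldots,x_5]]$ gives an NCCR, so it is MM \cite[4.5]{IW}. By \ref{dictionary}(3), it corresponds to a tuple of maximal rigid objects with eleven orbits each. Replace $k$ of them by the object $X$ of \ref{small}, which has nine. The result is an MM generator $N_k$ with $|N_k|=p-2k$. It is CM, being a summand of $\End_{\widehat S}(N_k)$.
\end{proof}

\begin{thm}\label{main}
The ring $R_p$ of \eqref{Rp} is a four-dimensional Gorenstein isolated canonical singularity. For each $0\le k\le r$ it has an MM module $M_k$ which is a CM generator and has $|M_k|=p-2k$. The algebras $\End_{R_p}(M_k)$ are pairwise not derived equivalent.
\end{thm}
\begin{proof}
The polynomial $f=x_1^2x_2+x_2^p+x_3^2x_4+x_4^p+x_5^p$ is $G$-invariant. So $R_p=\widehat S/(f)$ is Gorenstein of dimension four. The partial derivatives of $f$ vanish simultaneously only at the origin, and $G$ acts freely away from the origin. Hence $R_p$ is an isolated singularity.

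Give $x_1,x_3$ degree $\frac{p-1}2$ and the other variables degree $1$. Then $f$ is homogeneous of degree $p$, and the degrees of the variables sum to $p+2$. Thus $\C[x_1,\ldots,x_5]/(f)$ is a normal graded CM isolated singularity with $a$-invariant $-2$. Since this is negative, the singularity is rational \cite{Wa}. Its finite quotient is rational too, and a Gorenstein rational singularity is canonical.

By \ref{section} and \ref{fivefold}, $M_k:=N_k/fN_k$ is an MM module with $|M_k|=p-2k$. It is a CM generator because $N_k$ is. The last assertion holds since $K_0(\proj\End_{R_p}(M_k))\cong\Z^{p-2k}$.
\end{proof}

\begin{cor}\label{range}
Assertion \textnormal{(I)} holds in every dimension. Assertion \textnormal{(U)} holds for all normal $d$-sCY rings if and only if $d\le3$. For all $d\ge4$ and $r\ge1$, there is a complete local Gorenstein canonical singularity of dimension $d$ over $\C$ whose MMAs have Grothendieck groups of at least $r+1$ different ranks.
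\end{cor}
\begin{proof}
Assertion (I) is \ref{closed}. If $d\le2$, every reflexive module is modifying, so any two MM modules have the same additive closure and their MMAs are Morita equivalent. The case $d=3$ is \cite[4.16]{IW}. For $d\ge4$, take $R_p[[t_1,\ldots,t_{d-4}]]$ and apply \ref{main} and \ref{ascent}.
\end{proof}

\end{document}
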